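\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Main}[Thm]{Main Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Emp}[Thm]{}
\newcommand{\B}[1]{\mathbb{#1}}
\newcommand{\C}[1]{\mathcal{#1}}
\newcommand{\bo}{\mathbf}
\newcommand{\fr}{\mathfrak}
\newcommand{\wt}{\widetilde}
\newcommand{\Gm}{\Gamma}
\newcommand{\Dt}{\Delta}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Varieties with adelic symmetry]{On the classification of complex varieties\\ with adelic symmetry}
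\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Varshavsky characterized Shimura varieties, by seven properties, among
adelic towers equipped with a flat torsor and a map from it to a flag
variety. We classify projective towers which carry no additional data.
Every connected irreducible tower of smooth projective varieties, acted on
by a semisimple adelic or $p$-adic group of rank at least two, is an
automorphic fibration over a Shimura variety, up to a finite cover. The
rank condition cannot be omitted. The same classification holds for
connected irreducible quasi-projective towers equipped with Varshavsky's
data, without his seven properties. The main ingredient is that
Hecke-equivariant vector bundles on Shimura varieties are automorphic.
\end{abstract}
\maketitle

\section{Introduction}

A Shimura variety is a tower of algebraic varieties on which an adelic
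group acts. It is not the only tower with this symmetry. A Shimura
variety carries an equivariant torsor under a parabolic subgroup $Q$, so
every variety $F$ with an action of $Q$ gives an equivariant fibration
with fibre $F$. We call such fibrations automorphic, since for a
representation $F$ one obtains the automorphic vector bundles of
\cite{Ha}. The subject of this paper is the converse of this construction.

In order to explain Kazhdan's theorem \cite{Ka} on conjugation,
Varshavsky \cite{Va} considered triples formed by an adelic tower $X$, a
flat torsor $P$ on $X$, and a map from $P$ to a flag variety which is a
local isomorphism in the horizontal directions. His Main Theorem says that
a triple having seven properties a)--g) comes from a Shimura variety. He
pointed out that the omission of c) leads to fibrations in flag varieties,
and raised the problem of classifying the triples for which b), d) or e)
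fails \cite[Rem. 4.2]{Va}. These three properties say that the monodromy is
Zariski dense, that some stabilizer is dense in a maximal torus, and that
all stabilizers are elliptic.

Our Main Theorem (see Section 4) assumes only that the tower is connected
and irreducible, the latter in the sense in which a lattice in a product
is irreducible. It asserts that $X$ is an automorphic fibration in each of
two cases. In the first, $X$ is projective (or just proper over its
Shimura variety), the group has rank at least two, and neither the torsor
nor the dimension of $X$ is given. In the second, $X$ is quasi-projective
and is part of an arbitrary triple. This solves Varshavsky's problem for
connected irreducible towers. Along the way we prove that in rank at least
two every equivariant vector bundle on a Shimura variety, compact or not,
is automorphic.

Other characterizations of locally symmetric varieties use the automorphisms
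of the universal cover \cite{Na,Fr}, holomorphic tensors or geometric
structures \cite{CD,McK}, or Chern classes \cite{GP}. They require
positivity of the (log) canonical bundle, which fails for most
automorphic fibrations. For curves, Hecke symmetry is known to suffice
\cite{Mo1} (see also \cite{Kr}). The closest analogue known to us of our
result on vector bundles is the theorem of Sch\"afke and Singer \cite{SS}
on systems of two commuting Mahler equations.

Here is an outline of the proof. A preliminary step maps $X$ to a Shimura
variety. It applies the methods of Gromov--Schoen \cite{GS}, Simpson
\cite{Si} and Corlette--Simpson \cite{CS} to the $p$-adic local system
defined by the tower. The real problem is to control the action of the
Hecke correspondences on the fibres. For a triple we do this by showing
that the monodromy along a Hecke orbit is algebraic. For a vector bundle
we first find an invariant measurable metric by ergodic theory. The
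spectral gap of the Hecke operators gives a weak integrability property of
this metric, which subharmonicity turns into uniform bounds. By Montel's
theorem, the action of the group of rational points then extends to a real
Lie group. Finally, we embed every proper fibration equivariantly in a
projective bundle.

In Section 2 we collect general facts about towers, and in Section 3 we
construct the automorphic ones. Section 4 contains the Main Theorem, its
consequences, and examples showing that its hypotheses are needed. The
proof occupies Section 5. The ergodic argument is given in the appendix.

\medskip
\centerline{\bf Notation and conventions}
\smallskip

1) Varieties are complex. Flat algebraic connections have regular
singularities, as in the proof of \cite[Thm. 2.9]{Va}.

2) We fix a non-empty finite or countable set $\Sigma$. For $v\in\Sigma$
let $\bo H_v$ be an isotropic, absolutely simple, adjoint group over a
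finite extension $F_v$ of some $\B Q_p$. Let $E_v\subset\bo H_v(F_v)$ be
the subgroup generated by the unipotent elements; it is open and simple.
Let $E$ be a restricted product of the $E_v$ with respect to compact open
subgroups, and put $\rk E=\sum_v\rk_{F_v}\bo H_v$.

3) Neither $E$ nor any partial product of the $E_v$ has a proper open
normal subgroup. So these groups have no proper open subgroups of finite
index, and no non-trivial continuous homomorphisms to Lie groups.

4) The letter $S$ denotes a sufficiently small compact open subgroup of
$E$. The words ``invariant'' and ``equivariant'' refer to $E$, unless
another group is named.

\section{Preliminaries}

\begin{Emp}
A {\em tower} is a $\B C$-scheme $X$ with an action of $E$ such that
$X_S=S\backslash X$ is smooth and quasi-projective and $X\to X_S$ is a
pro-\'etale Galois cover with group $S$. All objects over $X$ are assumed
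to come from some $X_S$; for an equivariant object this includes the
action of $S$. We call $X$ {\em projective} if the $X_S$ are.

Suppose that $X$ is connected. As in \cite[\S5, Step 0]{Va}, choose a
connected component $\C X$ of the analytic space $X^{an}$, denote its
stabilizer by $\Dt_X\subset E$, and put $\Gm_S=\Dt_X\cap S$. Then $\Dt_X$
is dense in $E$, and
\[
X^{an}=[\C X\times E^{disc}]/\Dt_X,\qquad X_S^{an}=\Gm_S\backslash\C X .
\]
Let $\wt\Dt_X$ be the group of lifts of elements of $\Dt_X$ to the
universal cover $\wt X$ of $\C X$. The preimage of $\Gm_S$ in it is
$\pi_1(X_S)$. Equivariant finite \'etale covers of $X$ correspond to finite
$\wt\Dt_X$-sets. Their connected components are stable under $E$, and we
call these the {\em finite covers} of $X$.

A connected tower is {\em irreducible} if $\Dt_X$ projects injectively to
each $E_v$. This is automatic if $\Sigma$ has one element. A connected
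tower is {\em transitive} if its invariant rational functions are constant.
Finite covers of transitive towers are transitive.
\end{Emp}

\begin{Lem}\label{L:leaf}
Let $X$ be a connected tower. There are a dense invariant open subset
$X^\circ$ and an invariant morphism from $X^\circ$ to a smooth variety $T$,
whose very general fibre $Z$ is a transitive tower. The image of
$\pi_1(Z_S)$ in $\pi_1(X_S)$ is normal and does not depend on $Z$.
\end{Lem}
\begin{proof}
The invariant rational functions form a subfield of $\B C(X_S)$, which is
therefore of the form $\B C(T)$. It is algebraically closed in $\B C(X)$,
since a function with a finite orbit is invariant. Let $X^\circ$ be the
domain of definition of the map to $T$. After shrinking $T$, the map
$X_S^\circ\to T$ is smooth and is a topological fibre bundle, which gives
the last assertion. Everything is defined over a countable algebraically
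closed field $k$. A very general fibre is obtained from the generic one by
an extension of scalars $k(T)\subset\B C$. Hence it is connected, and it is
transitive because fields of invariants commute with extension of scalars.
\end{proof}

We call such a $Z$ a {\em general leaf} of $X$.

\begin{Emp}\label{E:harm}
Let $Y$ be a smooth connected quasi-projective variety. A {\em multivalued
logarithmic form} on $Y$ is the collection of roots of a monic polynomial
whose coefficients are logarithmic symmetric differentials, these roots
being $1$-forms locally on a dense open set. We use two sources of such forms.

a) Let $B$ be a simple group over a $p$-adic field $k$. A Zariski dense
representation $\pi_1(Y)\to B(k)$ admits an equivariant pluriharmonic map
of logarithmic energy growth to the building. Its differential defines a
multivalued logarithmic form, which does not depend on the map and is
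compatible with finite \'etale covers \cite[Thms. A and C]{DM}. If the form
vanishes, the map is constant, and the representation is bounded.

b) A semisimple local system on $Y$ has a tame pure imaginary pluriharmonic
metric, unique up to flat automorphisms. Such metrics are preserved by
pull-backs and tensor operations \cite[Part 5]{Mo2}. Hence the resulting
decomposition $\nabla=\nabla^u+\theta+\theta^*$, with $\nabla^u$ unitary, is
functorial. ``Tame'' means that the eigenvalues of $\theta$ form a
multivalued logarithmic form, and ``pure imaginary'' refers to their
residues. Both conditions hold if $\theta$ is nilpotent.
\end{Emp}

\begin{Lem}\label{L:forms}
Let $Z$ be a transitive tower. Then $\wt\Dt_Z$ has finite abelianization,
and every invariant multivalued logarithmic form on $Z$ is zero.
\end{Lem}
\begin{proof}
The invariant classes in $\varinjlim H^1(Z_S,\B Q)$ form a mixed Hodge
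substructure of one $H^1(Z_S,\B Q)$. It equals $a^*H^1(A,\B Q)$ for a
morphism $a$ from $Z_S$ to a semi-abelian variety $A$. For $e\in E$ the map
$a\circ e-a$ is zero on $H^1$, hence constant. These constants form a
homomorphism on $E$ with open kernel, so they vanish. Thus $a$ is invariant,
hence constant, and there are no non-zero invariant classes.

A homomorphism from $\wt\Dt_Z$ to a discrete group which kills $\pi_1(Z_S)$
extends continuously to $E$, so it is trivial. Therefore the abelianization
is a quotient of $\pi_1(Z_S)$. It is finite, since a homomorphism from it to
$\B Z$ is an invariant class.

The branches of an invariant multivalued form become single-valued on a
finite cover of a dense invariant open subset. There they are invariant
logarithmic forms on a transitive tower. They vanish, since logarithmic
$1$-forms are closed and inject into $H^1$.
\end{proof}

\section{Basic construction}

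\begin{Emp}\label{E:shim}
Let $\bo B$ be an absolutely simple adjoint group over a number field $K$,
with simply connected cover $\bo B^{sc}$. Suppose that
$\bo L=\Res_{K/\B Q}\bo B$ belongs to a Shimura pair \cite[3.1]{Va}. Let $D$
be the corresponding Hermitian symmetric domain, $\check D$ its compact
dual, and $J=\bo L(\B R)^0$. Suppose that $\Sigma$ is a set of finite places
of $K$ and that $E$ is the image of $\bo B^{sc}(\B A_{K,\Sigma})$ in
$\bo B(\B A_{K,\Sigma})$. Let $\Lambda\subset\bo L(\B Q)$ be the image of
the group of $\Sigma$-integral points of $\bo B^{sc}$, and let
$\Dt\subset\bo L(\B Q)\cap(J\times E)$ be commensurable with $\Lambda$.
We call
\[
\Sh=\varprojlim\,\Gm_S\backslash D,\qquad \Gm_S=\Dt\cap S,
\]
a {\em Shimura tower}. Up to finite covers, it is a connected Shimura
variety with a fixed level outside $\Sigma$. By strong approximation,
$\Dt$ is dense in $E$, and $\Dt E_v$ is dense in $J\times E$ for every $v$.

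Margulis' superrigidity theorem \cite[Ch. VIII, Thm. B]{Ma} gives the
following statement.

(M) {\em For every homomorphism $\Dt\to\GL_n(\B C)$, the Zariski closure of
its graph in $\GL_n\times\bo L_{\B C}$ is finite over $\bo L_{\B C}$.}

Since $\Dt$ is unbounded at the places of $\Sigma$, it follows that every
homomorphism $\Dt\to\GL_n(\B Z)$ has finite image.
\end{Emp}

\begin{Emp}\label{E:R}
Fix $o\in D$, let $Q\subset\bo L_{\B C}$ be the stabilizer of
$o\in\check D$, and put $\C R=\{g\in\bo L(\B C)\mid g(o)\in D\}$. By
\cite[Thm. 2.9]{Va}, $R_S=\Gm_S\backslash\C R$ is an algebraic subvariety of
the standard flat $\bo L_{\B C}$-torsor on $\Sh_S$. We obtain a connected
tower $R$, which is a $Q$-torsor over $\Sh$.

Let $R'$ be a Galois finite cover of $R$. The action of $Q$ lifts to an
action on $R'$ of a finite covering group of $Q$, which commutes with $E$
and with the Galois group. Together with the Galois group it generates an
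algebraic group $Q'$, an extension of $Q$ by a finite group, and $R'$ is an
equivariant $Q'$-torsor over $\Sh$.
\end{Emp}

\begin{Lem}\label{L:min}
Let $Y$ be either $\Sh$ or $R'$.

a) Invariant holomorphic functions on $Y$ are constant, and a non-empty
invariant constructible subset of $Y$ equals $Y$.

b) Every equivariant morphism from a non-empty tower to $Y$ is smooth and
surjective, and is a topological fibre bundle at each level.
\end{Lem}
\begin{proof}
a) It is enough to treat $R$. A closed analytic subset of $\C R$ which is
stable under $\Dt$ is stable under $J$. It is therefore tangent to all
right-invariant holomorphic vector fields, so it is empty or everything.
This applies to the level sets of an invariant function, and to the Zariski
closures of an invariant constructible set and of its complement.

b) The squares relating different levels are cartesian. Hence the locus in
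$Y$ over which one of the assertions fails is invariant. The image is all of
$Y$ by a), so this locus is not Zariski dense. By a) it is empty.
\end{proof}

\begin{Emp}\label{E:aut}
We call a tower $X$ over $\Sh$ {\em automorphic} if for some $R'$ the tower
$X\times_{\Sh}R'$ is {\em constant}, that is, equivariantly isomorphic over
$R'$ to $F\times R'$, where $F$ is a variety with trivial action of $E$.
Automorphic vector bundles are defined in the same way.

By Lemma \ref{L:min}, an equivariant morphism $F_1\times R'\to F_2\times R'$
over $R'$ comes from a morphism $F_1\to F_2$. In particular, the action of
$Q'$ on $X\times_{\Sh}R'$ comes from an algebraic action on $F$, and
\[
X\cong R'\times^{Q'}F .
\]
Conversely, a smooth quasi-projective $Q'$-variety $F$ has a linearized ample
line bundle, so $R'\times^{Q'}F$ is a tower. This tower is connected and
irreducible if $Q'$ permutes the components of $F$ transitively. Equivariant
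morphisms over $\Sh$ between such towers correspond to $Q'$-morphisms
between their fibres.
\end{Emp}

\begin{Emp}\label{E:triple}
Let $G$ be any connected linear algebraic group and $\check M$ any
homogeneous $G$-variety. Extending \cite[3.4]{Va}, we mean by a {\em triple}
the following data:

i) a tower $X$;

ii) an equivariant $G$-torsor $P\to X$ with an invariant flat connection $\C H$;

iii) an invariant $G$-equivariant map $\rho:P\to\check M$ whose differential
is an isomorphism from each $\C H_p$ onto $T_{\rho(p)}\check M$.

A triple is {\em automorphic} if the towers $X$ and $P$ are. Their fibres then
form a $Q'$-equivariant $G$-torsor $F_P\to F$, and $\rho$ comes from a map
$F_P\to\check M$. Moreover, $R'$ has an invariant parallelism given by the
Maurer--Cartan form of $\bo L$, and in this parallelism the connection form
on $F_P\times R'$ is constant along $R'$. So apart from $R'$ the triple is
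given by data of finite type. For $R'=R$ these are data ii) and iii) on the
variety $\bo L_{\B C}\times^QF$, equivariant for $\bo L_{\B C}$ in place of $E$.
\end{Emp}

\section{Main Theorem and its applications}

\begin{Main}\label{T:main}
Let $X$ be a connected irreducible tower.

a) There is an equivariant morphism $\pi$ from $X$ to a Shimura tower $\Sh$.
It is smooth and surjective, with connected fibres.

b) If $\rk E\geq2$ and $\pi$ is proper, then $X$ is automorphic.

c) Every triple with underlying tower $X$ is automorphic.
\end{Main}

Part b) will be deduced from its linear version.

\begin{Thm}\label{T:vb}
If $\rk E\geq2$, then every equivariant algebraic vector bundle on a Shimura
tower is automorphic. That is, it equals $R'\times^{Q'}V_0$ for some $R'$ and
some algebraic representation $V_0$ of $Q'$.
\end{Thm}

Combining the Main Theorem with \ref{E:aut}, we get the classification
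announced in the introduction.

\begin{Cor}
Let $\rk E\geq2$. The connected irreducible projective towers are exactly the
towers $R'\times^{Q'}F$, where $\Sh$ is a projective Shimura tower and $F$ is a
smooth projective $Q'$-variety whose components are permuted transitively.
\end{Cor}

It is now easy to single out the Shimura towers themselves.

\begin{Cor}
Let $X$ be as in b) or c) of the Main Theorem. Then $X$ is a Shimura tower if
and only if it is transitive and $X_S$ contains no homogeneous space of a
linear algebraic group of positive dimension.
\end{Cor}
\begin{proof}
The conditions are necessary, by Lemma \ref{L:min} and the hyperbolicity of
$\Sh_S$. Conversely, write $X=R'\times^{Q'}F$. If $X$ is transitive, the
$Q'$-invariant rational functions on $F$ are constant, so $Q'$ has a dense
orbit by Rosenlicht's theorem. This orbit embeds in $X_S$, so it is finite.
As $F$ is connected, it is a point.
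\end{proof}

\begin{Ex}
The rank condition cannot be omitted. Let $E=\mathrm{PSL}_2(\B Q_p)$. It is
the amalgam of two maximal compact subgroups $S_1,S_2$ along an Iwahori
subgroup $I$. Let $\Sh$ be a tower of compact Shimura curves with $\Dt$
torsion-free, and let $\C L$ be the square of its canonical bundle. The covers
$\Sh_I\to\Sh_{S_i}$ are \'etale of degree $p+1>2$. By Riemann--Roch, there is
a section
\[
s\in H^0(\Sh_I,\C L),\qquad s\notin H^0(\Sh_{S_1},\C L)+H^0(\Sh_{S_2},\C L).
\]
Let $S_1$ act on $V=\C L\oplus\C O$ in the standard way, and let $S_2$ act by
the standard action conjugated by the unipotent automorphism defined by $s$.
The two actions agree on $I$. They make $V$ an equivariant extension of $\C O$
by $\C L$, which by the choice of $s$ has no invariant splitting.

Suppose that the projective tower $\B P(V)$ were automorphic. Then $Q'$ would
act on the affine line of splittings, with linear part twice a root. Comparing
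weights, we see that the unipotent radical would act trivially. So $Q'$ would
have a fixed point, that is, $V$ would have an invariant splitting.
\end{Ex}

\begin{Rem}
a) To place \cite{Va} in our setting, let $\Sigma$ consist of all finite
places at which his group is isotropic, so that $\rk E=\infty$. Fix a level at
the finitely many remaining places, and pass to a connected component. A
triple with properties a)--g) then gives a connected irreducible tower, by
\cite[Thm. 4.1]{Va}. We do not prescribe a global group, so we have no use for
properties f) and g), which serve there to identify $\bo L$ and $\Dt$.

b) Irreducibility cannot be omitted in part b): multiply the tower $\B P(V)$
above by a projective Shimura tower for another set of places.

c) Connectedness cannot be omitted either. Let $B\subset\mathrm{PGL}_2$ be the
group of affine maps of $\B C\subset\B P^1$. Then
$[\B C\times\mathrm{PGL}_2(\B A^\infty)]/B(\B Q)$ underlies a triple in the
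sense of \cite{Va}, and all its components of small level are isomorphic to
$\B G_m$.

d) We do not know whether part b) holds for all quasi-projective towers, that
is, when $\pi$ is not proper and no triple is given.
\end{Rem}

\section{Proof of the Main Theorem}

Steps 1 and 2 prove part a), and Steps 3 and 4 prove part c). Theorem
\ref{T:vb} is proved in Step 5, and part b) in Step 6.

\medskip
{\bf Step 1}. Construction of period maps.

\begin{Prop}\label{P:per}
Let $X$ be a connected tower with general leaf $Z$, let $B$ be a simple adjoint
complex group, and let $j:\wt\Dt_X\to B(\B C)$ be a homomorphism such that
$j(\pi_1(Z_S))$ is Zariski dense. Put $\Dt'=j(\wt\Dt_X)$ and
$\Gm'=j(\pi_1(X_S))$. Assume that $X$ is transitive or that
$[\Dt':\Gm']=\infty$.

Then the traces of $\Ad\Gm'$ generate a number field $K$, and $B$ has a
$K$-form $\bo B$ such that $\bo L=\Res_{K/\B Q}\bo B$ belongs to a Shimura
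pair. The group $\Dt'$ lies in $\bo L(\B Q)$ and is a dense subgroup of $J$, the
group $\Gm'$ is arithmetic, and there is a $j$-equivariant holomorphic map
$\wt X\to D$.
\end{Prop}
\begin{proof}
I) Let $j':\wt\Dt_X\to B(\B C)$ be any homomorphism for which $\pi_1(Z_S)$ acts
irreducibly on $\fr b=\Lie B$. We claim that the traces of $\Ad j'(\pi_1(X_S))$
are algebraic integers.

The group $j'(\pi_1(Z_S))$ is either finite or Zariski dense. In the first case
its normalizer is finite, and we are done by Lemma \ref{L:leaf}. In the second
case choose a finitely generated field $k_0$ with $j'(\pi_1(X_S))\subset B(k_0)$.
The commensurator of this group also lies in $B(k_0)$, so the whole image of
$j'$ does. If some trace is not an algebraic integer, we can embed $k_0$ in a
$p$-adic field $k$ so that this trace has absolute value greater than one. The
form on $Z$ given by \ref{E:harm} a) is invariant, hence zero by Lemma
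\ref{L:forms}. So $\Ad j'(\pi_1(Z_S))$ is bounded, and by Burnside's theorem it
spans an order in $\mathrm{End}(\fr b_k)$. Its normalizer in $B(k)$ is then
bounded as well. This is a contradiction, since the normalizer contains
$j'(\pi_1(X_S))$.

II) Let $h$ and $\nabla=\nabla^u+\theta+\theta^*$ be the metric and the
decomposition of \ref{E:harm} b) for the local system $\Ad j$ on $X_S$. By
functoriality, the decomposition is $\wt\Dt_X$-invariant and compatible with the
Lie bracket. Hence the flat connections
\[
\nabla_t=\nabla^u+t\theta+t^{-1}\theta^*,\qquad |t|=1,
\]
define a continuous family of homomorphisms $j_t:\wt\Dt_X\to B(\B C)$. For $t$
near $1$ they satisfy the assumption of I), so their traces on $\pi_1(X_S)$ do
not depend on $t$. Fix such a $t$ of infinite order, and an isomorphism $\phi$
from $\nabla$ to $\nabla_t$.

By Lemma \ref{L:forms}, $\theta$ is nilpotent along every general leaf. On such
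a leaf $h$ is therefore tame and pure imaginary for both connections, and by
uniqueness $\phi$ multiplies $h$ by a scalar. Since $\det\phi$ is constant and
the general leaves are dense, we may assume that $\phi$ is unitary. Then it is
$\nabla^u$-parallel and conjugates $\theta$ into $t\theta$. As in
\cite[\S4]{Si}, its eigenspaces form a polarized complex variation of Hodge
structure.

III) Let $\mathsf H$ be the grading operator of this variation. It is
$\nabla^u$-parallel, with $[\mathsf H,\theta]=-\theta$ and
$[\mathsf H,\theta^*]=\theta^*$. These conditions determine it up to an additive
scalar. Applied to the bracket, $\mathsf H$ gives another flat map
$\wedge^2\fr b\to\fr b$, hence a multiple of the bracket. So there is a unique
normalization in which $\mathsf H$ is a derivation. It has integral eigenvalues
and is $\wt\Dt_X$-invariant.

By I) and Vinberg's theorem \cite{Vi}, $K$ is a number field and $B$ has a
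$K$-form $\bo B$ such that $\Gm'$ lies in an arithmetic subgroup of
$\bo L(\B Q)$. As $K$ is the trace field, $\Gm'$ is Zariski dense in $\bo L$.
Also $\Dt'\subset\bo L(\B Q)$, since $\Dt'$ commensurates $\Gm'$.

The above applies to all conjugates of $j$ under $\Aut(\B C)$. Each of them
preserves a Hermitian form and the Killing form, so it has real traces. Thus $K$
is totally real. By uniqueness, complex conjugation takes $\mathsf H$ to
$-\mathsf H$. We obtain a $\wt\Dt_X$-invariant polarized rational variation of
Hodge structure on $\Lie\bo L$, given by homomorphisms from the circle to $J$.
Let $D$ be their $J$-conjugacy class and $\Phi:\wt X\to D$ the period map. The
group $\Dt'$ preserves $D$, so it lies in $J$.

IV) The map $\Phi$ is not constant, because $\Gm'$ is infinite and discrete.
Modulo an arithmetic group containing $\Gm'$, it is a dominant morphism to a
quasi-projective variety followed by a closed immersion \cite[Thm. 1.1]{BBT}.
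If $[\Dt':\Gm']$ were finite, we could choose this arithmetic group to contain
$\Dt'$, and $X$ would not be transitive. So the index is infinite under either
assumption.

Let $d$ be the generic rank of $\Phi$, and let $\mu$ be the $2d$-dimensional
Hausdorff measure on $\Phi(\wt X)$ for a $J$-invariant metric. Some closed
$d$-dimensional algebraic subset of $X_S$ meets every component of a general
fibre of the period map. By the Schwarz lemma for period maps, the pull-back of
the metric to a resolution of this subset is bounded by a metric of Poincar\'e
type. Hence $\mu(\Gm'\backslash D)<\infty$.

Thus $\mu$ is a non-zero Radon measure. It is invariant under the closure $H$ of
$\Dt'$ in $J$, and $H$ acts properly on $D$. It follows that $\Gm'$ is a lattice
in $H$, and $\Gm'\cap H^0$ is a lattice in $H^0$.

V) By Zariski density, $H^0$ is normal in $J$. If $H^0\neq J$, then
$H^0\cap\bo L(\B Q)=1$. In this case $H^0$ is compact, and $\Dt'$ embeds in the
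discrete group $H/H^0$, in which $\Gm'$ has finite index. This was excluded. So
$\Dt'$ is dense in $J$, the measure $\mu$ is $J$-invariant, and $d=\dim D$.

Griffiths transversality now shows that the eigenvalues of $\mathsf H$ lie in
$\{-1,0,1\}$, so we have a Shimura pair. After shrinking $S$ or passing to a
finite \'etale cover of $X_S$, the period map is a dominant morphism to a smooth
arithmetic quotient of $D$ \cite{Bo}. Such a morphism has image of finite index
on fundamental groups. Therefore $\Gm'$ is arithmetic.
\end{proof}

{\bf Step 2}. Proof of part a). Write $\Dt=\Dt_X$.

I) For $v\in\Sigma$ choose an embedding $F_v\subset\B C$, and let $j_v$ be the
composition $\wt\Dt_X\to\Dt\to\bo H_v(\B C)$. A general leaf is connected, so
$\pi_1(Z_S)$ has dense image in $S$, and hence Zariski dense image in $\bo H_v$.
The projection of $\Gm_S$ to $E_v$ is bounded, and that of $\Dt$ is not. So
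Proposition \ref{P:per} applies, and gives a group $\bo L_v$ and a domain $D_v$.
Since $X$ is irreducible, $\Dt$ embeds in $\bo L_v(\B Q)$.

II) The group $\Gm_S$ is an irreducible lattice in $\Aut(D_v)^0$, commensurated
by the dense subgroup $\Dt$. Let $u\in\Sigma$. By superrigidity for
commensurators \cite[Ch. VII, \S5]{Ma}, the projection of $\Dt$ to a simple
factor of $\Aut(D_u)^0$ extends continuously to $\Aut(D_v)^0$. Hence $j_u$ is
isomorphic to a conjugate of $j_v$ under $\Aut(\B C)$. So $K$, $\bo B$ and the
embedding $\Dt\subset\bo B(K)$ do not depend on $v$, and for each $v$ we have an
embedding $K\subset F_v$ with $\bo B_{F_v}=\bo H_v$.

Since $\Dt$ is dense in $E$, we see by looking at traces that $K$ is dense in
each $F_v$, and that different $v$ give different places of $K$. By strong
approximation, the closure $\overline{\Gm}_S$ of $\Gm_S$ in
$\bo B(\B A_K^\infty)$ is commensurable with the image of
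$\prod_w\bo B^{sc}(\C O_w)$. Its projection to the places of $\Sigma$ is $S$.
Therefore $E$ is the image of $\bo B^{sc}(\B A_{K,\Sigma})$.

III) Let $N\subset\overline{\Gm}_S$ be the kernel of the projection to $S$. It
does not depend on $S$, so $\Dt$ normalizes it. It is commensurable with the
image of $\prod_{w\notin\Sigma}\bo B^{sc}(\C O_w)$, so its normalizer $N'$ in
$\bo B(\B A_K^{\infty,\Sigma})$ is compact (compare \cite[\S5, Step 2, VII]{Va}).
The group $\bo L(\B Q)\cap(J\times E\times N')$ is thus discrete in $J\times E$.
It contains $\Dt$ and a subgroup of finite index in $\Lambda$, and both of these
are lattices. Hence $\Dt$ is commensurable with $\Lambda$ and defines a Shimura
tower.

The period map descends to a $\Dt$-equivariant map $\C X\to D$. This gives $\pi$,
which is algebraic by \cite{Bo}. By Lemma \ref{L:min} it is smooth, surjective and
a fibre bundle. Its fibres are connected, since $\C X$ is connected and $D$ is
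contractible.

\medskip
{\bf Step 3}. Monodromy on transitive towers.

\begin{Prop}\label{P:mon}
Let $Z$ be a transitive tower over $\Sh$, and let $j:\wt\Dt_Z\to\GL_n(\B C)$ be a
homomorphism. Then the Zariski closure of the image of $\wt\Dt_Z$ in
$\GL_n\times\bo L_{\B C}$ is finite over $\bo L_{\B C}$.
\end{Prop}
\begin{proof}
I) By Lemma \ref{L:min}, $\Dt_Z$ has finite index in $\Dt$, and the kernel $\Pi$ of
$\wt\Dt_Z\to\Dt_Z$ is the fundamental group of a component of a fibre. In
particular, $\Pi$ is finitely generated. If $j(\Pi)$ is finite, we divide by it and
apply (M). In this case it also follows that the Zariski closure of the image of
$j$ has semisimple identity component, and that the image is finite if it lies in
$\GL_n(\B Z)$.

It remains to show that the identity component $N$ of the Zariski closure of
$j(\Pi)$ is trivial. Passing to a finite cover, we may assume that the Zariski
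closure $A$ of $j(\wt\Dt_Z)$ is connected. Note that $N$ is normal in $A$.

II) If $N$ is not solvable, it maps onto a simple adjoint quotient of $A$. Apply
Proposition \ref{P:per} to this quotient. It shows that the image of $\Pi$ is a
discrete subgroup of a connected adjoint Lie group, normalized by a dense
subgroup. So this image is trivial, a contradiction.

III) Suppose that $N$ is solvable and non-trivial. Dividing by $[N,N]$, we may
assume that $N$ is commutative. Then $j(\Pi)\cap N$ is a finitely generated abelian
group, Zariski dense in $N$. The group $\Pi$ acts on it through a finite quotient,
and by I) so does $\wt\Dt_Z$. Hence $N$ is central in $A$. By I) again, $A/N$ is
semisimple. Thus $A$ has a commutative quotient of positive dimension, which
contradicts Lemma \ref{L:forms}.
\end{proof}

{\bf Step 4}. Proof of part c).

I) Let $Z$ be a general leaf of the connected tower $Y=P\times_{\Sh}R$. Consider the
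product of $P$ and the standard flat $\bo L_{\B C}$-torsor. Its pull-back to $Z$ has
a tautological section. In a horizontal trivialization this section is a map
\[
\varphi:\wt Z\to G\times\bo L_{\B C},
\]
equivariant for the monodromy of $\wt\Dt_Z$. The invariant map $\rho$ is constant on
$Z$, so $\varphi$ is an immersion by \ref{E:triple} iii).

Let $A\subset G\times\bo L_{\B C}$ be the Zariski closure of the monodromy. The
connections are regular, so the horizontal reduction to $A$ is algebraic. Hence
$\varphi$ induces an invariant morphism $Z\to A\backslash(G\times\bo L_{\B C})$,
which must be constant. By Proposition \ref{P:mon},
\[
\dim Z\leq\dim A=\dim\bo L=\dim R .
\]

II) Let $Y^\circ\to T$ be as in Lemma \ref{L:leaf}. General leaves map onto $R$, so by
I) the map $Y^\circ\to T\times R$ is dominant and generically finite. The closed set
over which it is not finite \'etale is invariant. By Lemma \ref{L:min} it has the
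form $T_1\times R$, and we remove $T_1$ from $T$. Then $Y^\circ$ corresponds to a
finite set with an action of $\pi_1(T)\times\wt\Dt_R$. Let $R'$ be the cover defined
by the kernel of the action of $\wt\Dt_R$. The tower $Y'=P\times_{\Sh}R'$ contains a
dense open constant subtower $T'\times R'$.

III) By Lemma \ref{L:min}, an invariant constructible property of fibres over $R'$
holds for all fibres once it holds for one. Thus $T'$ is dense in every fibre
$Y'_r$. Fix one fibre $F_P=Y'_{r_0}$, and let $W\subset F_P\times Y'$ be the closure
of the diagonal copy of $T'\times R'$. For general $r$, and hence for all $r$, the
fibre $W_r$ is the closure of $T'$.

The projections $W_r\to F_P$ and $W_r\to Y'_r$ are bijective for $r=r_0$, and hence
for all $r$. So $W\to F_P\times R'$ and $W\to Y'$ are bijective birational morphisms
to smooth schemes. By Zariski's main theorem they are isomorphisms, and $P$ is
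automorphic. By \ref{E:aut} the action of $G$ comes from an action on $F_P$.
Therefore $X=P/G$ is automorphic too.

\medskip
{\bf Step 5}. Proof of Theorem \ref{T:vb}. Let $V$ be an equivariant vector bundle of
rank $n$ on $\Sh$.

I) Invariant subbundles of constant bundles on $R'$ are constant. So we may pull $V$
back to the tower of $\Dt\cap\Lambda$, push it forward to that of $\Lambda$, and
assume that $\Dt=\Lambda$. The space $\Omega=\Sh(\B C)$ has an invariant probability
measure and is a quotient of $\bo B^{sc}(\B A_K)/\bo B^{sc}(K)$. Each $E_v$ acts on it
ergodically. By Clozel's theorem \cite{Cl} it has a {\em spectral gap}: there are no
almost invariant unit vectors among the functions of mean zero in $L^2(\Omega)$.
Proposition \ref{P:meas} of the appendix gives an invariant measurable Hermitian
metric $h$ on $V$.

II) Extend $V_S$ to a vector bundle on a normal crossing compactification of $\Sh_S$,
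and choose a smooth metric $h_0$ on the extension. Put
\[
f(x)=\max_{0\neq\xi\in V_x}\bigl|\log(|\xi|_h/|\xi|_{h_0})\bigr| .
\]
We claim that $f^{1/2}\in L^1(\Omega)$.

For $g\in E$ define $\ell_g$ in the same way, comparing $g^*h_0$ with $h_0$. Since $h$
is invariant, $|f(gx)-f(x)|\leq\ell_g(x)$. Since $g$ acts algebraically,
$\ell_g=O(1+\sum|\log|z_i||)$ near the boundary $\prod z_i=0$ of a compactification at
a suitable level. By the Schwarz lemma, the invariant volume form is bounded there by
a multiple of the Poincar\'e volume form. Hence $\ell_g^{1/2}$ is integrable.

Put $f_m=\min(f,m)^{1/4}$. Then $\|gf_m-f_m\|_2^2\leq\int\ell_g^{1/2}$, and the right
hand side takes finitely many values when $g$ runs over a compact subset of $E_v$. By
the spectral gap the variances of the $f_m$ are bounded. Their medians are bounded
too, so $\sup_m\|f_m\|_2<\infty$. This proves the claim.

III) The pull-back $\C V$ of $V$ to $D$ is holomorphically trivial, since $D$ is Stein
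and contractible. An element $\delta\in\Dt$ acts on it by a holomorphic map
$c_\delta:D\to\GL_n(\B C)$. Since $\delta$ preserves $h$, for $\delta$ and $z$ in fixed
compact subsets of $J$ and $D$ we have, almost everywhere,
\[
u_\delta(z):=\log\max(\|c_\delta(z)\|,\|c_\delta(z)^{-1}\|)\leq f(z)+f(\delta z)+O(1).
\]
By II), the functions $u_\delta^{1/2}$ are bounded in $L^1_{loc}$. They are square roots
of non-negative subharmonic functions, and the mean value inequality for such functions
holds, up to a constant, with any positive exponent \cite[Thm. 2.1]{LS}. Therefore the
$u_\delta$ are locally uniformly bounded.

Let $\wt J$ be the closure of $\Dt$ in the group of holomorphic automorphisms of $\C V$
lying over elements of $J$, regarded as pairs with a component in $J$. By Montel's
theorem $\wt J\to J$ is proper, and it is onto since $\Dt$ is dense. Its kernel is a
compact group of bundle automorphisms, which acts faithfully on one fibre. So $\wt J$ is
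a Lie group. Its Lie algebra has a unique ideal mapping isomorphically onto $\Lie J$,
namely the derived algebra of the centralizer of the Lie algebra of the kernel. Extending
scalars, we get a $\Dt$-equivariant action of $\Lie\bo L_{\B C}$ on $\C V$.

IV) The algebra $\Lie\bo L_{\B C}$ trivializes the tangent bundle of $\C R$. Hence its
action defines an invariant flat holomorphic connection on the pull-back of $V$ to $R$.
Let $j:\wt\Dt_R\to\GL_n(\B C)$ be the monodromy, and let $A\subset\GL_n\times\bo L_{\B C}$
be the group of Proposition \ref{P:mon}. The map $\wt R\to\C R\subset\bo L(\B C)$ lifts to
the finite covering $A^0$. This lift is equivariant for a subgroup of finite index in
$\wt\Dt_R$. Its projection to $\GL_n$ is therefore an invariant holomorphic frame of $V$ on
some Galois finite cover $R'$.

By Lemma \ref{L:min}, this frame spans the space $V_0$ of all invariant holomorphic
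sections on $R'$. So $Q'$ acts holomorphically on $V_0$. The action is algebraic: this is
automatic on a Levi subgroup, and the Lie algebra of the unipotent radical acts
nilpotently because it is a sum of root spaces. We have obtained an equivariant analytic
isomorphism $s$ from $V$ to $R'\times^{Q'}V_0$.

V) It remains to show that $s$ is algebraic. Unless $\bo L=\mathrm{PGL}_2$ over $\B Q$, the
boundary of $\Sh_S$ in its normal Baily--Borel compactification is empty or has codimension
at least two. Then $s$ extends to a map of reflexive coherent sheaves, and GAGA applies.

In the remaining case, move a given cusp to $\infty$, and let $u(z)$ be the logarithm of the
norm of $s$ for metrics chosen as $h_0$ was in II). The function $u$ is periodic on the upper
half-plane. The group $\Dt$ contains a map $z\mapsto mz$ with an integer $m>1$. This map acts
algebraically on both bundles and preserves $s$, so
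$u(mz)\leq u(z)+C\,\mathrm{Im}\,z$ for $\mathrm{Im}\,z\geq1$. Iterating, we get
$u(z)\leq C'\,\mathrm{Im}\,z$. Thus $s$ is meromorphic at the cusps, and Theorem \ref{T:vb} is
proved.

\medskip
{\bf Step 6}. Proof of part b).

I) By \ref{E:shim}, after passing to a finite cover of $\Sh$ we may assume that $\Dt$ acts
trivially on the integral cohomology of the fibres of $\pi$. Then $\Pic^0_{X/\Sh}$ is a
constant abelian scheme $A\times\Sh$, with trivial action on $A$. Let $\C L$ be an ample line
bundle on $X_S$. The map $e\mapsto e\C L\otimes\C L^{-1}$ is a cocycle $E\to\Mor(\Sh,A)$ which
vanishes on $S$. It defines an affine action of $E$ on
\[
W=(\Mor(\Sh,A)/A(\B C))\otimes\B Q .
\]

II) We claim that this action has a fixed point. Differentiation embeds $W\otimes\B R$ in the
space of $\Lie A$-valued holomorphic $1$-forms which extend to smooth compactifications. Such
forms are square integrable. So the linear action on $W$ preserves an inner product, and each
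$W^S$ is finite-dimensional. Moreover $W^{E_v}=0$ for every $v$, because an $E_v$-invariant
form gives a $J$-invariant $1$-form on $D$.

If $\Sigma$ has one element, then $E$ has property (T), and there is a fixed point in the
Hilbert completion. It lies in $W^S\otimes\B R$ and is the unique solution there of a system of
rational linear equations. So it lies in $W$.

Otherwise choose $u\neq v$ in $\Sigma$, and take $S$ of the form $S_v\times S^v$. Let $\tau$ be
the operator of averaging over a compact $S_v$-bi-invariant generating subset of $E_v$. By
strict convexity, $1-\tau$ is injective, hence bijective, on $W^{S_v\times S^v}$ for every $S^v$.
So for the affine action $\tau$ has a unique fixed point in $W^{S_v}$. This point is fixed by the
product of all factors other than $E_v$. In particular it is the unique fixed point of $E_u$,
and so $E_v$ fixes it too.

III) By II), we can replace $\C L$ by a positive power and twist it by an element of
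$\Mor(\Sh,A)$ so that the cocycle takes values in $A(\B C)$. The cocycle is then a homomorphism,
hence trivial. Thus $\Pic_{X/\Sh}$ has an invariant section which is ample on the fibres. A large
multiple of this section embeds $X$ equivariantly in a Severi--Brauer scheme over $\Sh$.

The corresponding Azumaya algebra is an equivariant vector bundle. By Theorem \ref{T:vb} it
becomes constant over some $R'$, and by \ref{E:aut} so does its multiplication. Hence
$X\times_{\Sh}R'$ is an invariant closed subscheme of $\B P^m\times R'$, smooth over $R'$. The
resulting map from $R'$ to the Hilbert scheme is invariant, so it is constant. This completes the
proof of the Main Theorem. \qed

\appendix
\section{On invariant measurable metrics}

For a factor of higher rank the following statement is due to Zimmer. To include products of
groups of rank one, we combine the uniqueness of algebraic hulls, used as in \cite{BF}, with a
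spectral gap argument of the kind found in \cite{Sch,Po}.

\begin{Prop}\label{P:meas}
Suppose that $\rk E\geq2$ and that $E$ acts on a standard probability space $(\Omega,\mu)$,
preserving $\mu$. Assume that each $E_v$ is ergodic and has a spectral gap. Then every measurable
equivariant complex vector bundle of finite rank on $\Omega$ has an invariant measurable Hermitian
metric.
\end{Prop}

We treat affine bundles first.

\begin{Lem}\label{L:aff}
Under these assumptions let $u\neq v$ be in $\Sigma$. Let $\C W\to\Omega$ be a measurable bundle of
finite-dimensional Euclidean affine spaces on which $E$ acts isometrically. Then $\C W$ has an
$E_u$-invariant section.
\end{Lem}
\begin{proof}
a) Let $W$ be the associated vector bundle and $I$ its space of $E_v$-invariant sections. Pointwise
inner products of elements of $I$ are constant. So $I$ is finite-dimensional, and $E_u$ acts
trivially on it. Call a sequence $f_n$ of sections or functions {\em almost invariant} if
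$ef_n-f_n\to0$ in measure for every $e\in E_v$. By the spectral gap, a uniformly bounded almost
invariant sequence of functions approaches the constants in $L^2$.

We claim that such a sequence of sections of $W$ approaches $I$. If not, subtracting the projections
to $I$ and passing to a subsequence, we may assume that $f_n\perp I$ and
$\|f_n\|_2\geq\varepsilon>0$. Weak limits of the $f_n$ lie in $I$, so $f_n\to0$ weakly. The pointwise
products $\langle f_n,f_m\rangle$ approach their mean values as $n,m\to\infty$. Hence we can choose
$\rk W+1$ indices for which the Gram matrix at some point of $\Omega$ is arbitrarily close to a
diagonal matrix with entries at least $\varepsilon^2$. This is impossible.

b) Choose a measurable section $\sigma$ of $\C W$, and put $b(g)=g\sigma-\sigma$. For a section $f$ of
$W$ let $q(f)$ be the least $t$ with $\mu(|f|>t)\leq1/4$. For $g\in E_u$ put
$r(g)=\inf_{\iota\in I}q(b(g)-\iota)$, and choose $\iota(g)\in I$ which attains this infimum to within $1$.

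We claim that $r$ is bounded. Suppose that $r(g_n)\to\infty$, and put
$f_n=(b(g_n)-\iota(g_n))/r(g_n)$. Since $E_u$ and $E_v$ commute, for $e\in E_v$ we have
\[
ef_n-f_n=(g_nb(e)-b(e))/r(g_n).
\]
So $f_n$ is almost invariant, and so is $\min(|f_n|,2)$. As $q(f_n)\to1$, we get $|f_n|\to1$ in measure.
Applying a) to the truncations of the $f_n$, we find that $\inf_{\iota\in I}q(f_n-\iota)\to0$. But this
infimum equals $1$, and the claim follows.

c) Three sets of measure at least $3/4$ meet in a set of positive measure. So the identity
$b(gg')=b(g)+gb(g')$ shows that $\iota:E_u\to I$ is a quasi-morphism. Every unipotent element of $E_u$ is
conjugate to its fourth power, and every element of $E_u$ is a product of a bounded number of unipotent
ones. Hence quasi-morphisms on $E_u$ are bounded. Therefore $q(b(g))$ is bounded on $E_u$.

d) Let $\psi\in L^2(\C W)$ be the function $\exp(-|w-\sigma|^2)$. By c), the products
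$\langle g\psi,\psi\rangle$ for $g\in E_u$ are bounded below by a positive constant. The shortest vector
$\psi_0$ in the closed convex hull of $E_u\psi$ is thus non-zero and $E_u$-invariant. By ergodicity it is
non-zero on almost every fibre. On such a fibre the convolution of $|\psi_0|^2$ with the Gaussian attains
its maximum on a non-empty compact set. The circumcentres of these sets form the required section.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:meas}]
We regard $\GL_n(\B C)$ as a real algebraic group. A closed non-compact subgroup $A\subset E_v$ is ergodic by
the Howe--Moore theorem. So it has an algebraic hull $H_A$: this is the smallest algebraic subgroup, up to
conjugacy, to which the structure group has an $A$-invariant measurable reduction \cite[\S9.2]{Zi}.

Two such reductions to $H_A$ are in constant relative position, by ergodicity. By minimality they differ by an
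element of $N(H_A)/H_A$. Hence the product $E^v$ of the factors other than $E_v$ acts on these reductions
through a measurable, and therefore continuous, homomorphism to a Lie group. This homomorphism is trivial.
So every $A$-invariant reduction to $H_A$ is $E^v$-invariant.

Fix $u\in\Sigma$ and put $H=H_{E_u}$. We have just seen that the reduction to $H$ is $E$-invariant, and it
remains to show that $H$ is compact. If $\Sigma=\{u\}$, then $E_u$ has rank at least two. In this case $H$ is
amenable by cocycle superrigidity \cite[\S10.1]{Zi}, and then compact by property (T)
\cite[Thm. 9.1.1]{Zi}.

Otherwise choose $v\neq u$ and a discrete infinite cyclic subgroup $A\subset E_v$. Its hull is amenable
\cite[\S9.2]{Zi}, and the reduction to it is $E_u$-invariant. So $H$ is amenable. Thus
$H=C\ltimes(T\ltimes U)$, where $C$ is compact, $T$ is the identity component of a split torus, and $U$ is the
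unipotent radical. Suppose that $H\neq C$. Put $H'=CU$ if $T\neq1$, and $H'=C[U,U]$ if $T=1$. Then $H/H'$ is a
Euclidean space of positive dimension on which $H$ acts isometrically. Lemma \ref{L:aff} gives an
$E_u$-invariant reduction to $H'$, contrary to the minimality of $H$.
\end{proof}

\end{document}
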